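\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Ec{\mathcal E}
\def\Jc{\mathcal J}
\def\e{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cof}{cof}

\title{Orientation-Preserving Extension of Deformations,\\
Quasiconvex Energies and Homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study elastic energies that are infinite for non-positive Jacobians and blow up as the Jacobian tends to zero. An extension theorem is proved in every dimension $n\ge2$. A deformation with bounded local energy that is uniformly close to an affine map can be joined to this map across a thin layer, with positive Jacobian and with energy proportional to the volume of the layer. The density is assumed comparable to a polyconvex function whose growth is stable under products and inversion, such as $1+|F|^p+|\cof F|^p(\det F)^{1-p}$ with $p>n$. For these densities, weak lower semicontinuity is shown to be equivalent to $W^{1,p}$-quasiconvexity, which gives the existence of minimizers without polyconvexity. Periodic homogenization holds with the usual multi-cell formula.
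\end{abstract}

\section{Introduction}

In \cite{GOW}, Griso, Orlik and Wackerle continue a deformation of a textile into its holes, one cell at a time, with a bound independent of the cell size. Their energy is infinite for non-positive Jacobians. Their extension need not respect this constraint, because it only serves to derive estimates. Here we look for an extension that does respect it and can therefore be used as a competitor.

The lack of such competitors is the obstacle in two old problems. For finite densities with $p$-growth, quasiconvexity characterizes weak lower semicontinuity \cite{Mo,AF}, and periodic energies can be homogenized \cite{Br,Mu}. The proofs join a sequence to its affine limit by a cut-off, which may make the Jacobian negative. For densities that blow up as $\det F\to0^+$, Ball proved the existence of minimizers under polyconvexity \cite{B77}. Existence under quasiconvexity is Problem~1 of his list \cite{B02}. Ball and Murat \cite{BM} showed that $W^{1,p}$-quasiconvexity is necessary for lower semicontinuity and left its sufficiency open.

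The closest result known to us is due to Conti and Dolzmann \cite{CD}, who identify the relaxed energy provided that the quasiconvex envelope is polyconvex. In the plane, orientation-preserving cut-offs exist for uniformly bi-Lipschitz or quasiconformal sequences \cite{BK,BKa}. For $p<n$ the constraint is flexible and convex integration applies \cite{KRW}. For the homogenization of incompressible materials, an upper bound is proved in \cite{RS}.

We solve both problems in every dimension, for the densities with the growth \eqref{H} and \eqref{W}. Theorem~\ref{T1} gives the homogenized limit. Theorem~\ref{T2} gives the characterization of lower semicontinuity and the existence of minimizers. Both follow from the extension result in Proposition~\ref{P}.

To prove this result we create a perforated structure and, as in \cite{GOW}, fill it cell by cell. The cells are Whitney cubes, each with one hole. An immersion of the structure is used to pull the deformation back to smaller and smaller scales, so that it tends to the identity at the boundary. The holes are filled by compositions of the deformation and its inverse. These devices come from the torus trick of Kirby \cite{K} and Edwards--Kirby \cite{EK}, and from its Lipschitz version by Sullivan \cite{S,TV}.

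Compositions do not in general have finite energy. They do once random translations are inserted between the factors, an idea used in \cite{CD}. The translations, however, destroy the cancellations between a map and its inverse on which the construction depends. The main new step, Lemmas~\ref{L3} and \ref{L4}, restores these cancellations at finite cost.

The last section compares the results with earlier ones and states what is not covered.

\section{Preliminary results for deformations}

Throughout, $n\ge2$, $p>n$ and $a=1-n/p$. We write $B_r=\{|x|<r\}$, $A(s,t)=\{s<|x|<t\}$, and $I_d$ for the identity map. Fix $H:\R^{n\times n}\to[1,+\infty]$, equal to $+\infty$ on $\{\det F\le0\}$. On $\{\det F>0\}$ we assume that $H$ is finite, continuous and polyconvex, and that
\begin{equation}\label{H}
H(FG)\le c_0H(F)H(G),\qquad H(F^{-1})\det F\le c_0H(F),\qquad |F|^p\le c_0H(F).
\end{equation}
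The model case is $H(F)=1+|F|^p+|\cof F|^p(\det F)^{1-p}$.

\begin{definition}
A deformation of an open set $U$ is a continuous map $u\in W^{1,p}_{loc}(U)^n$ with $H(\nabla u)\in L^1_{loc}(U)$. We set
\[
\Ec(u,U)=\int_UH(\nabla u)\,dx,\qquad d(u)=\sup_U|u-I_d|.
\]
\end{definition}

Three elementary facts will be used.
\begin{itemize}
\item[(i)] There is $m_0$ such that
\begin{equation}\label{poly}
H(F)\le C\big(|F|+|F^{-1}|\big)^{m_0}\qquad\text{if }\det F>0.
\end{equation}
Indeed, write $F=R_1DR_2$ with $R_1,R_2\in SO(n)$ and $D$ positive and diagonal. For an integer $k\simeq\log(|F|+|F^{-1}|)$, the matrix $D^{1/k}$ lies in a fixed compact subset of $\{\det>0\}$, and \eqref{H}$_1$ applies.

\item[(ii)] By Morrey's inequality, a deformation is locally H\"older continuous with exponent $a$, with a constant controlled by its energy.

\item[(iii)] By an \emph{immersion} of a compact set $K\subset\R^n$ we mean a smooth map $\alpha$ into $\R^n$ with positive Jacobian near $K$. It is injective on all balls $B(x,\varrho)$, $x\in K$, for some $\varrho>0$. Let $g$ be a deformation of $U\supset\alpha(K)$ with $d(g)$ small. Then there is exactly one point $\alpha^*g(x)\in B(x,\varrho)$ with
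\[
\alpha\big(\alpha^*g(x)\big)=g\big(\alpha(x)\big).
\]
Locally, $\alpha^*g=\alpha^{-1}\circ g\circ\alpha$. Hence $\alpha^*g$ is a deformation, and
\[
d(\alpha^*g)\le C\,d(g),\qquad \Ec(\alpha^*g,K)\le C\,\Ec(g,U),
\]
with $C$ depending on $\alpha$. The operation $\alpha^*$ commutes with composition and inversion wherever both sides are defined.
\end{itemize}

The first lemma is a local form of the invertibility theorem in \cite{B81}.

\begin{lemma}\label{Linv}
Let $u$ be a deformation of a bounded open set $U$ with $d(u)\le\eta$, and let $V=\{z\in U:\dist(z,\partial U)>2\eta\}$. Then $u$ is a bijection from $u^{-1}(V)$ onto $V$. Its inverse is a deformation of $V$, with
\[
d(u^{-1})\le\eta,\qquad \Ec(u^{-1},V)\le c_0\,\Ec(u,U).
\]
\end{lemma}

\begin{proof}
The degree of $u$ at the points of $V$ is one, and $\det\nabla u>0$ a.e. By the area formula, a.e. $z\in V$ has exactly one preimage $w(z)$. For $\varphi\in C_c^\infty(V)$, a change of variables and the Piola identity give
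\[
\int_Vw_i\,\partial_k\varphi\,dz=\int_Ux_i\,(\cof\nabla u)_{kj}\,\partial_j(\varphi\circ u)\,dx
=-\int_U(\cof\nabla u)_{ki}\,\varphi\circ u\,dx .
\]
Thus $\nabla w=(\nabla u)^{-1}\circ w$, and \eqref{H}$_2$ gives the energy bound. By \eqref{H}$_3$, $w$ has a continuous representative. The identities $u\circ w=I_d$ on $V$ and $w\circ u=I_d$ on $u^{-1}(V)$ hold a.e., and hence everywhere.
\end{proof}

The second lemma is a weighted version of the averaging argument of \cite{CD}.

\begin{lemma}\label{Lcomp}
Let $u$ and $v$ be deformations of $U$ and $V$, with $\Ec(u,U)<\infty$. For $\tau\in\overline B_r$, let $\sigma_\tau$ map an open neighborhood of $v(V)$ into $U$. Assume that $\sigma_\tau(z)$ is smooth in $(\tau,z)$ and that $|\nabla\sigma_\tau-\mathbf I|\le1/2$. Assume also that, for $\tau$ uniformly distributed in $B_r$, the law of $\sigma_\tau(z)$ has density at most $\rho(z)$, with $\rho$ locally bounded.

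Then $u\circ\sigma_\tau\circ v$ is a deformation for a.e. $\tau$, and for every Borel function $\omega\ge0$
\begin{equation}\label{comp}
\fint_{B_r}\int_V\omega\,H\big(\nabla(u\circ\sigma_\tau\circ v)\big)\,dx\,d\tau
\le C\,\Ec(u,U)\int_V\omega\,\rho(v)\,H(\nabla v)\,dx .
\end{equation}
For the translations $t_\tau(z)=z+\tau$ one can take $\rho=|B_r|^{-1}$.
\end{lemma}

\begin{proof}
Let $u_j$ be mollifications of $u$, and let $V'\Subset V$. Integrating first in $\tau$, we get
\[
\fint_{B_r}\int_{V'}|\nabla u_j-\nabla u|^p\big(\sigma_\tau(v)\big)\,|\nabla v|^p\,dx\,d\tau\longrightarrow0 .
\]
Along a subsequence, and for a.e. $\tau$, we may therefore pass to the limit in the chain rule for $u_j\circ\sigma_\tau\circ v$. Estimate \eqref{comp} follows from \eqref{H}$_1$, again by integrating first in $\tau$.
\end{proof}

\section{The structure}

\subsection{Parameterization of the cells}

Let $O\subset\R^n$ be bounded and open, and let $Y=(0,1)^n$. The \emph{cells} of $O$ are the maximal closed dyadic cubes $Q=x_Q+\ell_Q\overline Y\subset O$ with $\ell_Q\le1$ and $\dist(Q,\partial O)\ge\operatorname{diam}Q$. They form a locally finite tiling of $O$. The sides of touching cells differ by a factor of at most $4$, and $\ell_Q=1$ away from a bounded neighborhood of $\partial O$. Let $p_Q\in\Z^n$ be the lower corner of the unit dyadic cube containing $Q$.

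A \emph{formal immersion} is a continuous pair $(f,G)$ with values in $\R^n\times\{\det>0\}$. It is \emph{holonomic} on an open set if $f$ is smooth there and $\nabla f=G$. We use two forms of the $h$-principle of Hirsch and Gromov, see \cite[\S7.2]{EM}.
\begin{itemize}
\item[(h1)] Let $P\subset\R^n$ be a compact polyhedron of dimension less than $n$, and let $P'$ be a subpolyhedron. A formal immersion defined near $P$ and holonomic near $P'$ is homotopic, near $P$, to a holonomic one. The homotopy consists of formal immersions and is stationary near $P'$.
\item[(h2)] An immersion of a closed annulus whose gradient is null-homotopic in $\{\det>0\}$ can be joined to $I_d$ by a $C^1$-continuous path of immersions.
\end{itemize}

\begin{lemma}\label{L1}
There exist $L>10+\sqrt n$, a smooth orientation-preserving embedding $\beta:\overline B_{10}\to Y$, and a finite set $\mathcal T$ of immersions of $Y^*=\overline Y\setminus\beta(B_1)$ into $B_L$, with the following properties.
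\begin{itemize}
\item[(a)] For $\Theta\in\mathcal T$, the map $\Theta\circ\beta$ is joined to $I_d$ by a $C^1$-continuous path of immersions of $\overline{A(1,10)}$ into $B_L$.
\item[(b)] For every $O$ there is a map $\Psi:O\to\R^n$, equal to $I_d$ where $\dist(x,\partial O)>L$, such that for every cell $Q$
\[
\Psi(x_Q+\ell_Qx)=p_Q+\Theta_Q(x)\qquad\text{for some }\Theta_Q\in\mathcal T
\]
and all $x$ in a fixed neighborhood of $Y^*$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1. A formal solution.} Let $Q'$ be the cube concentric with $Q$ of side $\frac{11}{10}\ell_Q$. Two such cubes meet only if the cells touch. Let $\psi_Q$ be the rescaled copy of a fixed non-negative bump function, positive on $Q$ and supported in $Q'$, and put $\varphi_Q=\psi_Q/\sum_{\widetilde Q}\psi_{\widetilde Q}$. Define
\[
f=\sum_Q\varphi_Qf_Q,\qquad G=\sum_Q\varphi_Q\,\ell_Q^{-1}\,\mathbf I,\qquad
f_Q=\begin{cases}I_d&\text{if }\ell_Q=1,\\ p_Q&\text{if }\ell_Q<1.\end{cases}
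\]
This formal immersion equals $(I_d,\mathbf I)$ away from a bounded neighborhood of $\partial O$. Color the cells with a number of colors depending only on $n$, so that touching cells have different colors.

The \emph{state} of $Q$ consists of the relative positions and the colors of $Q$ and of the cells touching it, together with the restriction of $(f,G)$ to $Q'$ in the normalized form
\[
x\longmapsto\big(f(x_Q+\ell_Qx)-p_Q,\ \ell_QG(x_Q+\ell_Qx)\big).
\]
For touching cells, $p_Q-p_{\widetilde Q}\in\{-1,0,1\}^n$. If $Q$ touches a unit cell, then $\ell_Q\ge1/4$. So only finitely many states occur as $O$ and $Q$ vary.

\emph{Step 2. Correction near the faces.} We treat the colors one after the other. Suppose that $(f,G)$ is holonomic near the union $\Sigma$ of the boundaries of the cells already treated, and that finitely many states are possible. Let $Q$ have the current color. If the pair is holonomic near $\partial Q$, we leave it unchanged.

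Otherwise (h1), with $P=\partial Q$ and $P'=\partial Q\cap\Sigma$, gives a homotopy $(f_t,G_t)$. We replace the pair by $(f_{\chi(x)}(x),G_{\chi(x)}(x))$, where $0\le\chi\le1$ and $\chi=1$ near $\partial Q$. The support of $\chi$ is taken so close to $\partial Q$ that it lies in $Q'$ and meets $\Sigma$ only in the open set where the homotopy is stationary. The new pair is a formal immersion on $O$, holonomic near $\Sigma\cup\partial Q$. The changes made for cells of the same color have disjoint supports.

We choose the homotopy and $\chi$ once and for all for each state. The new state of a cell is then determined by its old state, the old states of the cells touching it, and the differences $p_Q-p_{\widetilde Q}$. Hence the number of states stays finite. Each color enlarges the region where $(f,G)\ne(I_d,\mathbf I)$ by a bounded distance.

\emph{Step 3. Conclusion.} Let $\Psi$ be the final map $f$. By finiteness, all the normalized pairs are holonomic in one neighborhood of $\partial Y$. Choose $\beta$ so that $Y^*$ lies in this neighborhood, and let $\mathcal T$ be the set of normalized maps. The gradient of $\Theta\circ\beta$ extends to $\overline B_{10}$ as $(G\circ\beta)\nabla\beta$, where $G$ is normalized, so it is null-homotopic. Now (h2) gives the paths in (a), and we take $L$ large enough.
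\end{proof}

\subsection{Parameterization of the whole structure}

Set $\alpha_Q=\Theta_Q\circ\beta$ and $\beta_Q=x_Q+\ell_Q\beta$. The \emph{hole} of $Q$ is $\beta_Q(\overline B_8)$. A cell is \emph{outer} if $\dist(Q,\partial O)\le2L$. The union $S$ of the outer cells lies within distance $3L$ of $\partial O$.

\begin{definition}
A filling of a map $u$ is a deformation of $B_9$, with values in $B_{10}$, that equals $u$ on $A(8,9)$.
\end{definition}

\begin{lemma}\label{L2}
There are $\eta_1>0$ and $C$, independent of $O$, such that the following holds. Let $g$ be a deformation of $\{\dist(x,O)<3L\}$ with $d(g)\le\eta_1$, and put $g_Q=g(p_Q+\cdot)-p_Q$. Assume that for every outer cell $\Ec(g_Q,B_{2L})\le\Lambda$, and that $\alpha_Q^*g_Q$ has a filling $u_Q$ with $\Ec(u_Q,B_9)\le\Lambda$. Then there is a deformation $\widehat g$ of $\R^n$ with
\[
\widehat g=g\ \text{ on }O\setminus S,\qquad \widehat g=I_d\ \text{ on }\R^n\setminus O,\qquad
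d(\widehat g)\le\sqrt n,\qquad \Ec(\widehat g,S)\le C\Lambda|S| .
\]
\end{lemma}

\begin{proof}
On $O$ minus the holes of the outer cells, set $\widehat g=\Psi^*g$. This is $g$ on $O\setminus S$. On an outer cell it reads
\[
\widehat g(x_Q+\ell_Qx)=x_Q+\ell_Q\,\Theta_Q^*g_Q(x).
\]
Since $\mathcal T$ is finite, the map is well defined for small $\eta_1$. On $\beta_Q(B_9)$, for $Q$ outer, set $\widehat g=\beta_Q\circ u_Q\circ\beta_Q^{-1}$. The two definitions agree on $\beta_Q(A(8,9))$, so $\widehat g$ is a deformation of $O$.

By (iii) and scaling, every outer cell satisfies $\Ec(\widehat g,Q)\le C\Lambda|Q|$. On such a cell we also have $|\widehat g-I_d|\le\sqrt n\,\ell_Q\le\dist(\cdot,\partial O)$. Thus $\widehat g-I_d$ belongs to $W^{1,p}(O)^n$ and tends to zero at $\partial O$. Its extension by zero is continuous and belongs to $W^{1,p}(\R^n)^n$.
\end{proof}

\subsection{Filling the holes}

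We first treat the special maps
\[
f^\tau=f^{-1}\circ t_\tau\circ f .
\]
If $d(f)\le r$ and $|\tau|\le r$, then $d(f^\tau)\le3r$.

\begin{lemma}\label{L3}
Let $\alpha$ be an immersion of $\overline{A(1,10)}$ into $B_L$, and let $M>0$. For every small enough $r>0$ there is a constant $C$ with the following property. If $f$ is a deformation of $B_{2L}$ with $d(f)\le r$ and $\Ec(f,B_{2L})\le M$, then for a.e. $\tau\in B_r$ the map $\alpha^*(f^\tau)$ has a filling $u_\tau$, and
\[
\fint_{B_r}\Ec(u_\tau,B_9)\,d\tau\le C .
\]
Moreover, $u_\tau(x)$ is defined and continuous for all $(\tau,x)\in B_r\times B_9$.
\end{lemma}

\begin{proof}
\emph{Step 1. The translation dies out on a sphere.} In this step the constants depend on $\alpha$ and $M$, but not on $r$. Put $h=\alpha^*f$ and $s(x)=|x|-2$. By Lemma~\ref{Linv} and (ii), both $h$ and $h^{-1}$ are uniformly H\"older continuous on $A(3/2,19/2)$. Therefore
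\begin{equation}\label{hold}
c\,s(x)^{1/a}\le\dist\big(h(x),h(\partial B_2)\big)\le C\,s(x)^a\qquad\text{for }x\in A(2,9).
\end{equation}
Let $\Delta$ be the regularized distance to $h(\partial B_2)$ \cite[Ch.~VI]{St}. It is smooth off this set, is comparable to the distance, and has bounded gradient. Let $\theta$ be a cut-off function equal to $0$ on $B_3$ and to $1$ outside $B_4$. With $m=a^{-2}$, define
\[
\lambda=\theta+(1-\theta)\Delta^m,\qquad \sigma_\tau(z)=\alpha^{-1}\big(\alpha(z)+\lambda(z)\tau\big),
\]
where $\alpha^{-1}$ is the local inverse near $z$.

The functions $\lambda$ and $\nabla\lambda$ are bounded, so $|\nabla\sigma_\tau-\mathbf I|\le1/2$ for small $r$. The law of $\sigma_\tau(z)$ has density at most $\rho(z)=C(r\lambda(z))^{-n}$. By \eqref{hold},
\begin{equation}\label{dens}
\rho(h(x))\le C\,r^{-n}s(x)^{-nm/a}\qquad\text{on }A(2,9).
\end{equation}
On $A(2,9)$ set $\Gamma_\tau=h^{-1}\circ\sigma_\tau\circ h$. By Lemma~\ref{Lcomp}, this is a deformation for a.e. $\tau$. It equals $\alpha^*(f^\tau)$ on $A(5,9)$.

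For $s\le1/2$, \eqref{hold} gives $\lambda(h)\le Cs^{am}=Cs^{1/a}$. For $s\ge1/2$ the same bound holds because $\lambda$ is bounded. The H\"older continuity of $h^{-1}$ then yields
\begin{equation}\label{move}
|\Gamma_\tau(x)-x|\le C\big(r\lambda(h(x))\big)^a\le Cr^as(x)\le\frac{s(x)}{100},
\end{equation}
provided that $r$ is small.

\emph{Step 2. The sphere is collapsed to a point.} Fix an integer $k$ with
\begin{equation}\label{k}
nk\ge1+2m_0+nm/a .
\end{equation}
Let $\phi$ be smooth on $(0,\infty)$, with $\phi'>0$, $\phi(t)=2+t^{1/k}$ for $t\le1$, and $\phi(t)=t$ for $t\ge7$. Then $R(x)=\phi(|x|)x/|x|$ is a diffeomorphism from $\R^n\setminus\{0\}$ onto $\{|x|>2\}$. Define
\[
u_\tau=R^{-1}\circ\Gamma_\tau\circ R\quad\text{on }B_9\setminus\{0\},\qquad u_\tau(0)=0 .
\]
By \eqref{move}, this map is well defined, takes values in $B_{10}$ and equals $\alpha^*(f^\tau)$ on $A(8,9)$.

Let $0<|x|<9$, $z=R(x)$, $s=s(z)$ and $x'=u_\tau(x)$. By \eqref{move}, both $|x|$ and $|x'|$ are comparable to $s^k$. In particular, $u_\tau(x)$ is jointly continuous also at $x=0$. The singular values of $\nabla R(x)$ are comparable to $1/|x|$ in the tangential directions, and to $s/|x|$ in the radial one. So the matrices $P=|x|\nabla R(x)$ and $P'=|x'|\nabla R(x')$, as well as their inverses, have norm at most $C/s$. Moreover,
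\[
\nabla u_\tau(x)=\frac{|x'|}{|x|}\,(P')^{-1}\,\nabla\Gamma_\tau(z)\,P,\qquad \det\nabla R(x)\ge c\,s^{1-nk}.
\]
Now \eqref{H}$_1$, \eqref{poly} and a change of variables give
\[
\Ec(u_\tau,B_9\setminus\{0\})\le C\int_{A(2,9)}s^{\,nk-1-2m_0}\,H(\nabla\Gamma_\tau)\,dz .
\]
By \eqref{comp}, \eqref{dens} and \eqref{k}, the mean of the right-hand side over $\tau$ is at most $Cr^{-n}M^2$. Whenever it is finite, the continuous map $u_\tau$ belongs to $W^{1,p}(B_9)^n$, since a point is removable.
\end{proof}

The special maps can now be joined to the identity.

\begin{lemma}\label{L4}
Let $O\Subset U$ be bounded open sets, let $K\subset O$ be compact, and let $M,\delta>0$. For every small enough $r>0$ there is a constant $C$ with the following property. If $f$ is a deformation of $U$ with $d(f)\le r$ and $\Ec(f,U)\le M$, then there are maps $c^\tau:\R^n\to\R^n$, jointly continuous in $(\tau,x)\in B_r\times\R^n$, such that
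\[
c^\tau=f^\tau\ \text{ on }K,\qquad c^\tau=I_d\ \text{ on }\R^n\setminus O,\qquad d(c^\tau)\le\delta .
\]
For all $\tau$ outside a set of measure at most $\delta|B_r|$, the map $c^\tau$ is a deformation with $\Ec(c^\tau,O)\le C$.
\end{lemma}

\begin{proof}
Fix $\kappa>0$ such that $4L\kappa$ is smaller than $\delta$, $\dist(K,\partial O)$ and $\dist(O,\partial U)$. Dilate domain and target by $1/\kappa$. For the cells of the dilated set $O$, the pair $(p_Q,\alpha_Q)$ takes finitely many values. For each of them apply Lemma~\ref{L3} to $f(p_Q+\cdot)-p_Q$. Use Lemma~\ref{Lcomp} to bound the mean energy of $f^\tau$ itself.

By Chebyshev's inequality, outside a set of $\tau$ of relative measure $\delta$, the map $g=f^\tau$ satisfies the assumptions of Lemma~\ref{L2} with a fixed $\Lambda$, and has bounded energy on $O$. We take $c^\tau=\widehat g$ and scale back. The formulas defining $\widehat g$ make sense for every $\tau$ and depend continuously on it.
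\end{proof}

We turn to general deformations.

\begin{lemma}\label{L5}
Let $\alpha=\Theta\circ\beta$ with $\Theta\in\mathcal T$, and let $M>0$. There are $\eta>0$ and $C$ such that, for every deformation $y$ of $B_{2L}$ with $d(y)\le\eta$ and $\Ec(y,B_{2L})\le M$, the map $\alpha^*y$ has a filling of energy at most $C$.
\end{lemma}

\begin{proof}
\emph{Step 1. Elementary transitions.} Choose points $\alpha_0=I_d,\alpha_1,\dots,\alpha_N=\alpha$, $N\ge2$, on the path given by Lemma~\ref{L1}(a). We take consecutive points so close in $C^1$ that a cut-off produces immersions $\gamma_i$ of $\overline{A(1,10)}$ with
\[
\gamma_i=\alpha_{i-1}\ \text{ for }|x|\le4.5,\qquad \gamma_i=\alpha_i\ \text{ for }|x|\ge5.5 .
\]
Set $b_i=\alpha_i^*y$ and $T_i=\gamma_i^*y$. For small $\eta$,
\begin{equation}\label{T}
b_0=y,\qquad T_i=b_{i-1}\ \text{ on }A(1,4),\qquad T_i=b_i\ \text{ on }A(6,10).
\end{equation}
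The maps $b_i$, $b_i^{-1}$ and $T_i$ have energy at most $CM$.

Let $\delta=1/(40N)$. For $1\le i<N$ we apply Lemma~\ref{L4} twice, with $U=A(1.5,9.5)$:
\begin{itemize}
\item to $f=b_i$, with $K=\overline{A(6,7)}$ and $O=A(5,7.5)$, obtaining maps $c_i^\tau$;
\item to $f=b_i^{-1}$, with $K=\overline{A(3,4)}$ and $O=A(2,5)$, obtaining maps $e_i^\tau$.
\end{itemize}
We fix one radius $r\le\delta$ admissible in all these applications. Then we choose $\eta$ so small that $y$, $b_i$ and $T_i$ move points by at most $r$.

\emph{Step 2. Three compositions.} For $\tau=(\tau_i)$ and $\xi=(\xi_i)$ in $(B_r)^{N-1}$, define
\begin{align*}
Z&=T_N\circ t_{\xi_{N-1}}\circ b_{N-1}^{-1}\circ t_{\tau_{N-1}}\circ T_{N-1}\circ\cdots\circ T_2\circ t_{\xi_1}\circ b_1^{-1}\circ t_{\tau_1}\circ T_1
&&\text{on }A(3.2,6.8),\\
Z^{out}&=b_N\circ t_{\xi_{N-1}}\circ c_{N-1}^{\tau_{N-1}}\circ\cdots\circ t_{\xi_1}\circ c_1^{\tau_1}
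&&\text{on }A(6.2,9.5),\\
Z^{in}&=e_{N-1}^{\xi_{N-1}}\circ t_{\tau_{N-1}}\circ\cdots\circ e_1^{\xi_1}\circ t_{\tau_1}\circ y
&&\text{on }B_{3.8}.
\end{align*}
Each composition has fewer than $4N$ factors, so all its partial compositions move points by less than $1/10$.

On $A(6.2,6.8)$, by \eqref{T}, the factors of $Z$ group into the blocks $b_i^{-1}\circ t_{\tau_i}\circ b_i=c_i^{\tau_i}$. Hence $Z=Z^{out}$ there. On $A(3.2,3.8)$ they group into the blocks $b_i\circ t_{\xi_i}\circ b_i^{-1}=e_i^{\xi_i}$. Hence $Z=Z^{in}$ there. The three maps thus define one continuous map $\widetilde Z$ on $B_{9.5}$.

For $|x|>7.6$ all the $c_i^{\tau_i}$ act as the identity, so $\widetilde Z(x)=b_N(x+\sum_i\xi_i)$. Consequently, the map
\[
u(x)=\widetilde Z\Big(x-\sum\nolimits_i\xi_i\Big),\qquad x\in B_9,
\]
equals $b_N=\alpha^*y$ on $A(8,9)$ and takes values in $B_{10}$.

\emph{Step 3. Choice of the translations.} Let the $\tau_i$ and $\xi_i$ be independent and uniform in $B_r$. All the maps above depend continuously on them. Their energies, set to $+\infty$ for maps that are not deformations, are therefore Borel functions of $(\tau,\xi)$. With probability at least $1-2N\delta=19/20$, no $\tau_i$ and no $\xi_i$ is exceptional in Lemma~\ref{L4}.

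We apply Lemma~\ref{Lcomp} repeatedly, from right to left, and obtain three bounds.
\begin{itemize}
\item The mean of the energy of $Z$ over $(\tau,\xi)$ is at most $C$.
\item For each non-exceptional $\tau$, the mean of the energy of $Z^{out}$ over $\xi$ is at most $C$. Here we use that the maps $c_i^{\tau_i}$ do not depend on $\xi$.
\item For each non-exceptional $\xi$, the mean of the energy of $Z^{in}$ over $\tau$ is at most $C$, since the maps $e_i^{\xi_i}$ do not depend on $\tau$.
\end{itemize}
By the theorem of Fubini and Chebyshev's inequality, all three energies are at most $10C$ with probability at least $19/20-3/10>0$. For such a choice, $u$ is the required filling.
\end{proof}

\subsection{An extension result}

\begin{proposition}\label{P}
For every $M>0$ there are $\eta>0$ and $C$, depending only on $n$, $H$ and $M$, such that the following holds. Let $O$ be bounded and open, let $\kappa>0$, and let $y$ be a deformation of $\{\dist(x,O)<3L\kappa\}$ with
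\[
d(y)\le\eta\kappa,\qquad \Ec\big(y,B(x,2L\kappa)\big)\le M\kappa^n\quad\text{whenever }\dist(x,O)<L\kappa .
\]
Then there are a set $S\subset\{x\in O:\dist(x,\partial O)<3L\kappa\}$ and a deformation $\widehat y$ of $\R^n$ such that
\[
\widehat y=y\ \text{ on }O\setminus S,\qquad \widehat y=I_d\ \text{ on }\R^n\setminus O,\qquad
d(\widehat y)\le\sqrt n\,\kappa,\qquad \Ec(\widehat y,S)\le C|S| .
\]
\end{proposition}

\begin{proof}
By scaling we may assume $\kappa=1$. Lemma~\ref{L5} fills the hole of every outer cell, with uniform constants because $\mathcal T$ is finite. Lemma~\ref{L2} assembles the cells.
\end{proof}

\section{The non-linear elasticity problem}

Let $\Omega\subset\R^n$ be a bounded Lipschitz domain. The density $W:\R^n\times\R^{n\times n}\to[0,+\infty]$ is a Borel function. It is $Y$-periodic in the first variable, is continuous in the second one on $\{\det F>0\}$, and satisfies
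\begin{equation}\label{W}
\frac1{c_1}H(F)-c_1\le W(x,F)\le c_1H(F).
\end{equation}
No convexity is assumed for $W$. Since $|F^{-1}|^n\ge1/\det F$, \eqref{H} gives
\begin{equation}\label{det}
(\det F)^{1-p/n}\le|F^{-1}|^p\det F\le c_0^2H(F).
\end{equation}
Thus $W=+\infty$ for $\det F\le0$, and $W\to+\infty$ as $\det F\to0^+$.

\begin{remark}
Besides the model case, the assumptions on $H$ hold for
\[
H(F)=1+V(F)+V(F^{-1})\det F,\qquad V(F)=|F|^p+|\cof F|^q+(\det F)^s,\qquad q,s\ge1 .
\]
These functions are frame indifferent, so frame indifferent densities $W$ are admitted.
\end{remark}

For $y\in W^{1,p}(\Omega)^n$ set
\[
\Jc_\e(y)=\int_\Omega W\Big(\frac x\e,\nabla y\Big)dx,\qquad \Jc^{hom}(y)=\int_\Omega W^{hom}(\nabla y)\,dx,
\]
where
\begin{equation}\label{hom}
W^{hom}(F)=\inf_{k\in\mathbb N^*}\ \inf_{\varphi\in W^{1,p}_0(kY)^n}\ \fint_{kY}W(x,F+\nabla\varphi)\,dx .
\end{equation}
The density $W^{hom}$ also satisfies \eqref{W}. The upper bound follows by taking $\varphi=0$. The lower bound follows from Jensen's inequality, because $H$ is polyconvex and $p>n$.

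Moreover, $W^{hom}$ is upper semicontinuous on $\{\det F>0\}$, and hence Borel. To see this, test the formula at $G$ with $GF^{-1}\varphi$ and let $G\to F$. The integrands are dominated thanks to \eqref{H}$_1$.

Finally, let $\Gamma\subset\partial\Omega$ have positive surface measure, let $y_0\in W^{1,p}(\Omega)^n$ satisfy $\Ec(y_0,\Omega)<\infty$, and let $f\in L^1(\Omega)^n$. The elasticity problem is
\[
m_\e=\inf_{y\in\mathbf V}\Big(\Jc_\e(y)-\int_\Omega f\cdot y\,dx\Big),\qquad
\mathbf V=\big\{y\in W^{1,p}(\Omega)^n: y=y_0\text{ on }\Gamma\big\}.
\]

\section{Asymptotic behavior}

\subsection{The limit problem}

\begin{theorem}\label{T1}
Assume \eqref{H} and \eqref{W}, and let $\e_j\to0$.
\begin{itemize}
\item[(a)] If $y_j\rightharpoonup y$ in $W^{1,p}(\Omega)^n$, then $\Jc^{hom}(y)\le\liminf_j\Jc_{\e_j}(y_j)$.
\item[(b)] For every $y\in W^{1,p}(\Omega)^n$ there are $y_j\in y+W^{1,p}_0(\Omega)^n$ with $y_j\rightharpoonup y$ and $\Jc_{\e_j}(y_j)\to\Jc^{hom}(y)$.
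\end{itemize}
Consequently,
\[
\lim_{\e\to0}m_\e=\min_{y\in\mathbf V}\Big(\Jc^{hom}(y)-\int_\Omega f\cdot y\,dx\Big).
\]
\end{theorem}

\begin{proof}
\emph{Step 1. The lower bound.} We use the blow-up method of \cite{FM}. Passing to a subsequence, we may assume that the lower limit is a finite limit, that $y_j\to y$ uniformly, and that
\[
W(x/\e_j,\nabla y_j)\,dx\overset*\rightharpoonup\mu,\qquad H(\nabla y_j)\,dx\overset*\rightharpoonup\nu .
\]
The determinants converge weakly in $L^{p/n}(\Omega)$, and $t\mapsto t^{1-p/n}$ is convex. So \eqref{det} shows that $\det\nabla y>0$ a.e.

At a.e. $x_0\in\Omega$ the map $y$ is differentiable, and $F=\nabla y(x_0)$ has positive determinant. At a.e. such point, the rescaled measures $\rho^{-n}\mu(x_0+\rho\,\cdot)$ and $\rho^{-n}\nu(x_0+\rho\,\cdot)$ converge, as $\rho\to0$, to $\mu_0\,dx$ and $\nu_0\,dx$. Here $\mu_0$ and $\nu_0$ are the densities at $x_0$ of the absolutely continuous parts. It suffices to prove that $W^{hom}(F)\le\mu_0$.

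Choose $\rho_k\to0$ and a diagonal subsequence, relabelled $(y_k,\e_k)$, with $\e_k/\rho_k\to0$. We arrange that the maps
\[
v_k(x)=\rho_k^{-1}F^{-1}\big(y_k(x_0+\rho_kx)-y(x_0)\big)
\]
converge uniformly to $I_d$ on $(-2,2)^n$, and that on this cube
\[
H(F\nabla v_k)\,dx\overset*\rightharpoonup\nu_0\,dx,\qquad
W\Big(\frac{x_0+\rho_kx}{\e_k},F\nabla v_k\Big)dx\overset*\rightharpoonup\mu_0\,dx .
\]
Let $O_k\subset(-1,1)^n$ be a largest open cube such that $x_0+\rho_kO_k$ is a translate of a dilation of $Y$ with vertices in $\e_k\Z^n$. Then $|O_k|\to2^n$.

Fix a small $\kappa>0$. By \eqref{H}$_1$ we have $H(\nabla v_k)\le C_FH(F\nabla v_k)$. So, for large $k$, the map $v_k$ satisfies the assumptions of Proposition~\ref{P} for $O_k$, with a constant $M$ that depends on $F$ and $\nu_0$ but not on $\kappa$. After a change of scale, $F(\widehat v_k-I_d)$ is admissible in \eqref{hom}. The layer $S$ has measure at most $C\kappa$, and therefore
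\[
|O_k|\,W^{hom}(F)\le\int_{O_k}W\Big(\frac{x_0+\rho_kx}{\e_k},F\nabla\widehat v_k\Big)dx
\le\int_{(-1,1)^n}W\Big(\frac{x_0+\rho_kx}{\e_k},F\nabla v_k\Big)dx+C\kappa ,
\]
with $C$ independent of $k$ and $\kappa$. Letting $k\to\infty$ and then $\kappa\to0$ proves (a).

\emph{Step 2. Reduction to affine pieces.} For (b) we may assume $\Jc^{hom}(y)<\infty$, so that $\Ec(y,\Omega)<\infty$. Let $\delta>0$. Take a point $x_0$ of differentiability of $y$ which is a Lebesgue point of $H(\nabla y)$ and of $W^{hom}(\nabla y)$, with $\det F>0$ for $F=\nabla y(x_0)$. As $\rho\to0$, the maps
\[
v_\rho=\rho^{-1}F^{-1}\big(y(x_0+\rho\,\cdot)-y(x_0)\big)
\]
converge uniformly to $I_d$ on $B_3$, and $H(F\nabla v_\rho)\to H(F)$ in $L^1(B_3)$.

For small $\gamma>0$, apply Proposition~\ref{P} to $v_\rho$ with $O=A(1-\gamma,2)$ and $\kappa=\gamma/(6L)$. For small $\rho$ we obtain a deformation equal to $I_d$ on $B_{1-\gamma}$ and to $v_\rho$ near $\partial B_1$. Its energy on $A(1-\gamma,1)$ is at most $C_F\gamma$.

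We choose $\gamma$ small, depending on $x_0$, and scale back. On every small enough ball $B$ centered at $x_0$, this gives a deformation $z$ that equals $y$ near $\partial B$ and is affine with gradient $F$ on a concentric ball $B'$. It satisfies
\[
|z-y|\le\delta,\qquad \Ec(z,B\setminus B')\le\delta|B|,\qquad
|B|\,W^{hom}(F)\le\int_BW^{hom}(\nabla y)\,dx+\delta|B| .
\]
By Vitali's theorem, there are finitely many disjoint such balls whose complement in $\Omega$ carries an energy $\Ec(y,\cdot)$ of at most $\delta$. We set $z=y$ on this complement.

\emph{Step 3. The upper bound.} For each ball, choose $k$ and $\varphi$ that realize $W^{hom}(F)$ up to $\delta$, and extend $\varphi$ periodically. On every cube $\e k(i+Y)$, $i\in\Z^n$, contained in $B'$, add $\e\varphi(x/\e)$ to $z$. The resulting maps $z_\e$ have the boundary values of $y$, and
\[
\limsup_{\e\to0}\|z_\e-y\|_{L^\infty(\Omega)}\le\delta,\qquad
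\limsup_{\e\to0}\Jc_\e(z_\e)\le\Jc^{hom}(y)+C\delta .
\]
A diagonal sequence converges uniformly to $y$ with bounded energy, and hence weakly in $W^{1,p}(\Omega)^n$. Together with (a), this proves (b).

By \eqref{H}$_3$ and Poincar\'e's inequality, almost minimizers for $m_\e$ are bounded in $W^{1,p}(\Omega)^n$. The load term is weakly continuous and $\mathbf V$ is weakly closed. The last assertion thus follows from (a) and (b).
\end{proof}

\subsection{The quasiconvex problem}

Assume now that $W$ does not depend on $x$, and write $\Jc(y)=\int_\Omega W(\nabla y)\,dx$. Following \cite{BM}, $W$ is \emph{$W^{1,p}$-quasiconvex} if
\[
W(F)\le\int_YW(F+\nabla\varphi)\,dx\qquad\text{for all }F\in\R^{n\times n}\text{ and }\varphi\in W^{1,p}_0(Y)^n .
\]
By scaling, this means that $W^{hom}=W$.

\begin{theorem}\label{T2}
Assume \eqref{H} and \eqref{W}. The sequentially weakly lower semicontinuous envelope of $\Jc$ on $W^{1,p}(\Omega)^n$ is $\Jc^{hom}$. In particular, $\Jc$ is sequentially weakly lower semicontinuous if and only if $W$ is $W^{1,p}$-quasiconvex. In this case the functional
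\[
y\longmapsto\int_\Omega W(\nabla y)\,dx-\int_\Omega f\cdot y\,dx
\]
attains its minimum on $\mathbf V$, and every minimizer satisfies $\det\nabla y>0$ a.e.
\end{theorem}

\begin{proof}
Here $\Jc_\e=\Jc$ for all $\e$, so Theorem~\ref{T1} identifies the envelope. Thus $\Jc$ is lower semicontinuous if and only if $\Jc=\Jc^{hom}$. Testing with affine maps shows that this is equivalent to $W=W^{hom}$. The existence of a minimizer is then the last assertion of Theorem~\ref{T1}. The minimum is finite, so the Jacobian of a minimizer is positive a.e.
\end{proof}

\section{Comparison to \cite{B77} and \cite{CD}}

In \cite{B77} the density is polyconvex, and in \cite{CD} its quasiconvex envelope is. In both cases the lower bound comes from the weak continuity of minors. In Theorems~\ref{T1} and \ref{T2}, polyconvexity is required only of the comparison function $H$, which fixes the growth. The condition on $W$ itself in Theorem~\ref{T2} is necessary as well as sufficient. Unlike in \cite{BK,BKa}, the sequences are only assumed to have bounded energy, and the dimension is arbitrary.

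Two restrictions remain. First, the proof composes a deformation with its inverse, and so it needs \eqref{H}$_2$. It does not cover the growth $|F|^p+(\det F)^{-s}$, nor incompressible materials. Second, quasiconvexity is tested with $W^{1,p}_0$ functions, as the necessity in Theorem~\ref{T2} requires. We do not know whether Lipschitz test functions give the same condition under \eqref{W}.

\end{document}
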